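\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hs}{\mathsf H}
\newcommand{\cL}{\mathcal L}
\newcommand{\hdim}{\dim_{\rm H}}
\newcommand{\pdim}{\dim_{\rm P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Lineal extensions of thin sets and incidence bounds for tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that each line in a family contains $Q$ points of a set $E\subseteq B(0,1)\subseteq\R^n$ that are $\delta$-separated. We prove that the union of the lines has covering number $O((\log Q)^{2n+1}N_\delta(E))$ at scale $1/Q$ in the unit ball, however small $\delta$ is. This strengthens the Kakeya and Nikodym maximal estimates, and the proof, by quaternionic potential theory, is self-contained. We deduce dimension-free bounds for lineal extensions, and a Szemer\'edi--Trotter theorem for tubes in $\R^n$ that is sharp up to logarithms in all its parameters. A separate entropy argument carries the Guth--Solomon--Wang estimate for well-spaced tubes to every dimension.
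\end{abstract}

\maketitle

\section{Introduction and main results}

Let $E\subseteq\R^n$, $n\ge2$, and $s\in(0,1]$. Following Bushling and Fiedler \cite{BF}, let $L_s^{\rm H}(E)$ be the union of the lines $\ell$ with $\hdim(E\cap\ell)\ge s$. Define $L_s^{\rm P}(E)$ in the same way with packing dimension. How much larger than $E$ can these extensions be? For unions of segments this is Keleti's line segment extension problem \cite{Kel}, which is tied to the Kakeya conjecture. For $s<1$ the sections are thin, and the corresponding question is the following one \cite{Wol,Zha}.

\begin{conj}[Furstenberg set conjecture in $\R^n$]\label{conj}
If $E$ meets a line in every direction in a set of Hausdorff dimension at least $s$, then $\hdim E\ge\frac{n-1}{2}+\frac{n+1}{2}s$.
\end{conj}

We do not prove Conjecture \ref{conj}. We prove a sharp extension inequality for arbitrarily thin sections. We also obtain the conjectured exponent at a single scale, in every dimension, when either the sections or the lines are well spaced.

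Throughout, $d=n-1$, logarithms are in base $2$, and $N_r(A)$ is the least number of balls of radius $r$ covering $A$. Constants depend only on $n$ unless indicated.

\subsection{Extension of thin sets}

\begin{thm}\label{thm:ext}
Let $E\subseteq B(0,1)$, $0<\delta\le1$, and let $Q\ge2$ be an integer. Let $\cL$ be a family of lines, each containing $Q$ points of $E$ that are $\delta$-separated. Then
\[
N_{1/Q}\Big(B(0,1)\cap\bigcup\cL\Big)\lesssim(\log Q)^{2n+1}N_\delta(E).
\]
\end{thm}

Nothing is assumed about the lines or about how the $Q$ points are distributed, and the loss does not depend on $\delta$. Taking $E$ to be a ball of radius $Q\delta$ shows that the bound is sharp up to the logarithm.

\begin{cor}\label{cor:dim}
For every $E\subseteq\R^n$ and $s\in(0,1]$,
\[
\hdim L_s^{\rm H}(E)\le\frac{\hdim E}{s},\qquad
\pdim L_s^{\rm H}(E)\le\frac{\pdim E}{s},\qquad
\hdim L_s^{\rm P}(E)\le\frac{\pdim E}{s}.
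\]
\end{cor}

The last inequality says that $1$-packing extensions obey a mixed Hausdorff--packing bound, although they can raise either dimension separately \cite{BF}. We do not expect the corollary to be sharp for $s<1$.

\subsection{Szemer\'edi--Trotter bounds for tubes}

Here lines are graphs of maps $\ell(t)=x+tv$ with parameters $(x,v)\in[0,1)^{2d}$. We call $v$ the slope.

\begin{defn}
A finite family $\cL$ is \textbf{$(Q,\Delta)$-marked} if on each line we have chosen $Q$ points whose $t$-coordinates lie in $[0,1)$ and are $\Delta$-separated. We write $E$ for the set of all marked points.
\end{defn}

\begin{thm}\label{thm:st}
Let $0<\delta\le\Delta\le1$, $0<\theta\le1$ and $Q\ge2$. If $\cL$ is $(Q,\Delta)$-marked and has $\theta$-separated slopes, then
\[
N_\delta(E)\gtrsim\Big(\log\frac2\delta\Big)^{-C}Q|\cL|\,
\min\Big\{1,\ (\theta Q)^{d/2},\ (\theta Q)^{d}(\Delta/\delta)^{d/2}\Big\}.
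\]
\end{thm}

Apart from the logarithm, this is sharp for every admissible choice of $\delta,\Delta,\theta,Q$ (Example \ref{eg}). Three cases may be singled out.
\begin{itemize}
\item For $\theta=\Delta=\delta$ it is the Kakeya maximal estimate.
\item For $\delta\le\theta Q\Delta$ it gives, for tubes, the Szemer\'edi--Trotter type bound proved by Zhang \cite{Zha} for exact incidences.
\item For $\theta=\delta$, $|\cL|\sim\delta^{-d}$, $Q=\delta^{-s}$ and $\Delta\sim1/Q$ it gives the exponent of Conjecture \ref{conj}.
\end{itemize}
The spacing can instead be imposed on the lines, leaving the sections arbitrary.

\begin{thm}\label{thm:ws}
Let $\eps>0$ and $1\le W\le1/\delta$. If $\cL$ is $(Q,\delta)$-marked and its parameters $(x,v)$ are $1/W$-separated, then
\[
N_\delta(E)\gtrsim_\eps\delta^\eps Q|\cL|\,\min\Big\{1,\ (Q/W^2)^{d/2},\ (\delta W^2)^{-d}\Big\}.
\]
\end{thm}

This too is sharp. For $W=\delta^{-1/2}$, $|\cL|\sim\delta^{-d}$ and $Q=\delta^{-s}$ it again gives the exponent of Conjecture \ref{conj}.

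\begin{cor}\label{cor:gsw}
Let $\eps>0$ and $1\le W\le1/\delta$, let the parameters of $\cL$ be $1/W$-separated, and let $r\ge\delta^{-\eps}\max\{1,\delta^dW^{2d}\}$. The number $P_r$ of grid $\delta$-cubes that meet at least $r$ of the lines over $0\le t<1$ satisfies
\[
P_r\lesssim_\eps\delta^{-\eps}W^{2n}r^{-\frac{n+1}{n-1}}.
\]
\end{cor}

\section{Background on extension and incidence problems}

\subsection{History and context}

Keleti \cite{Kel} proved that extending segments to lines preserves Hausdorff dimension in the plane. Bushling and Fiedler \cite{BF} proved the packing analogue for $L_1^{\rm H}$, and doubling bounds in $\R^n$. Fiedler \cite{F1,F2} continued this work for $k$-planes. Keleti and M\'ath\'e \cite{KM} showed that the Kakeya conjecture implies Keleti's conjecture.

The Kakeya conjecture was proved in $\R^3$ by Wang and Zahl \cite{WZ}. Preprints of OpenAI prove the maximal conjecture in $\R^3$ and the set conjecture in $\R^4$ \cite{OA}. A further manuscript, which we know only through \cite{Kul}, proves local smoothing, and hence the Kakeya conjecture, in all dimensions. We therefore claim no novelty for the case $s=1$ of Corollary \ref{cor:dim} or the case $\theta=\Delta=\delta$ of Theorem \ref{thm:st}. None of these works is used below.

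Theorem \ref{thm:ext} goes beyond the maximal estimates. Write $F$ for the set on its left side. Since $N_\delta(F)\lesssim(\delta Q)^{-n}N_{1/Q}(F)$, the theorem contains the restricted weak-type Nikodym estimate. Applied directly, that estimate returns the theorem only with a loss of $(\delta Q)^{1-n}$, which is unbounded as the tubes become thin. Likewise, for $\Delta=\delta$ the Kakeya maximal estimate gives $(\delta Q)^d$ where Theorem \ref{thm:st} has $(\theta Q)^d$.

In the plane, Conjecture \ref{conj} is a theorem of Ren and Wang \cite{RW}. Stronger planar bounds under uniform perfectness were recently found in \cite{OS,CSWZ}. Corollary \ref{cor:gsw} was proved for $n=2,3$ by Guth, Solomon and Wang \cite{GSW}, using Fourier analysis. Their theorem also covers $2\le r<\delta^{-\eps}$, which ours does not. To our knowledge the cases $n\ge4$ are new.

\subsection{Origins of the method}

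The proof of Theorem \ref{thm:ext} follows the outline of Dvir's argument \cite{Dvi} and the method of multiplicities \cite{DKSS}. A potential with a well at each point of $E$ replaces the logarithm of a polynomial vanishing on $E$. The wells are modelled on $-1/|q|$. This choice was suggested by Arsovski's $p$-adic proof \cite{Ars}, in which the valuation of $\zeta^a-\zeta^b$ is proportional to $1/|a-b|_p$.

Since $-1/|q|$ is harmonic in three variables, we replace each real coordinate by an imaginary quaternion. Quaternionic plurisubharmonic functions and their Monge--Amp\`ere operator are due to Alesker \cite{Ale}. Using Monge--Amp\`ere mass in place of a dimension count goes back to Demailly \cite{Dem}, and regularity of envelopes by symmetric averaging goes back to Bedford and Taylor \cite{BT}. We prove the facts we need.

In \S\ref{s:inc} we count pairs of consecutive points, as in Sz\'ekely's proof of the Szemer\'edi--Trotter theorem \cite{Sze}. We also iterate an entropy form of the two-point count behind Bourgain's bush argument \cite{Bou}.

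\section{Preliminaries on quaternionic potentials}

\subsection{Basic definitions}

Let $e_1,e_2,e_3$ be the imaginary quaternion units. Let $X\cong\R^{3n}$ be the space of row vectors $q=(q_1,\dots,q_n)$ with $q_a=\sum_\alpha q_{a\alpha}e_\alpha$. Write $q=ye_1+Y$, where $y\in\R^n$ and $Y$ collects the $e_2$ and $e_3$ components, and identify $\R^n$ with $\{Y=0\}$. For real-valued $f$ put
\[
\Hs f=\Big(\sum_{\alpha,\beta}\bar e_\alpha e_\beta\,\frac{\partial^2f}{\partial q_{a\alpha}\partial q_{b\beta}}\Big)_{a,b=1}^n .
\]
This is a Hermitian quaternionic matrix. If the real Hessian is $D^2f=\sum_j\lambda_j\,\xi_j\otimes\xi_j$ with $\xi_j\in X$, then $\Hs f=\sum_j\lambda_j\xi_j^*\xi_j$. Moreover $w^*\xi^*\xi w=|\xi w|^2$ for each column $w\in\mathbb H^n$. Hence $D^2f\mapsto\Hs f$ preserves order, the trace of $\Hs f$ is the Laplacian of $f$, and
\[
\Hs(\gamma\circ f)=\gamma'(f)\,\Hs f+\gamma''(f)\,(\nabla f)^*\nabla f .
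\]
We have $\Hs|q|^2=6I$ and $\Hs|Y|^2=4I$, and therefore
\begin{equation}\label{eq:fund}
\Hs\Big(-\frac1{|q|}\Big)=\frac{3\,(|q|^2I-q^*q)}{|q|^5},\qquad
\Hs\ln|Y|=\frac{2\,(|Y|^2I-Y^*Y)}{|Y|^4}.
\end{equation}
These two matrices annihilate $q^*$ and $Y^*$, respectively.

For continuous $u$, the inequality $\Hs u\ge-AI$ is understood in the sense of distributions. It is a local condition. It is preserved by translations, averages, locally uniform limits, and the maps $q\mapsto qO$ with $O\in O(n)$.

Fix a smooth convex $\gamma$ with $\gamma(a)=\max\{a,0\}$ for $|a|\ge1$, and put $\chi(a,b)=b+\gamma(a-b)$. Then $\max\le\chi\le\max+1$, and
\begin{equation}\label{eq:max}
\Hs\chi(f,g)=\gamma'\,\Hs f+(1-\gamma')\,\Hs g+\gamma''\,\xi^*\xi,\qquad\xi=\nabla(f-g).
\end{equation}
Mollifying and rescaling $\chi$ shows that the condition $\Hs u\ge-AI$ is also preserved by maxima.

A Hermitian quaternionic matrix $M$ is unitarily diagonalizable, with $n$ real eigenvalues $\lambda_a$. Set $\det M=\prod\lambda_a$. Since $\sum\lambda_a^k=\operatorname{Re}\operatorname{tr}M^k$, Newton's identities show that $\det$ is a homogeneous real polynomial of degree $n$.

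\subsection{Some useful results}

\begin{lem}[Comparison]\label{lem:comp}
Let $\phi$ be continuous on $X$ with $\Hs\phi\ge0$. Let $\Omega$ be open, and let $\Psi\in C^2(\Omega)\cap C(\overline\Omega)$ be such that $\Hs\Psi$ has a nonzero null vector at every point of $\Omega$. Assume either that $\Omega$ is bounded, or that $\Omega=\{r_1<|Y|<r_2\}$ and $\phi,\Psi$ are $\Z^n$-periodic in $y$. If $\phi\le\Psi$ on $\partial\Omega$, then $\phi\le\Psi$ on $\Omega$.
\end{lem}

\begin{proof}
Let $\phi_\eps$ be a mollification of $\phi$, and let $f=\phi_\eps+\eps|Y|^2-\Psi$. At an interior maximum we would have $\Hs f\le0$. But a null vector $w$ of $\Hs\Psi$ gives $w^*(\Hs f)w\ge4\eps|w|^2$. So the maximum is attained on $\partial\Omega$. Let $\eps\to0$.
\end{proof}

Let $\mathbb T=X/\Z^{3n}$, with its probability measure $|\cdot|$.

\begin{lem}[Conservation of mass]\label{lem:mass}
If $u\in C^{1,1}(\mathbb T)$ and $A\in\R$, then $\int_{\mathbb T}\det(AI+\Hs u)=A^n$.
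\end{lem}

\begin{proof}
By approximation in $W^{2,n}$ we may take $u$ to be a trigonometric polynomial. Let $D$ be the symmetric $n$-linear form with $D(M,\dots,M)=\det M$. Expand $u$ in characters and integrate. The difference between the two sides is a linear combination of the numbers
\[
D(\xi_1^*\xi_1,\dots,\xi_j^*\xi_j,I,\dots,I),\qquad 1\le j\le n,\quad\xi_1+\dots+\xi_j=0 .
\]
Such a number is a multiple of the coefficient of $t_1\cdots t_j\,z^{n-j}$ in $\det(zI+\sum t_i\xi_i^*\xi_i)$. The matrix $\sum t_i\xi_i^*\xi_i$ annihilates every $w$ with $\xi_1w=\dots=\xi_{j-1}w=0$. These $w$ form a right $\mathbb H$-subspace of dimension at least $n-j+1$. So the determinant is divisible by $z^{n-j+1}$, and the coefficient vanishes.
\end{proof}

The next lemma takes the place of polynomial interpolation. The number $A$ plays the role of the degree.

\begin{lem}[Wells]\label{lem:wells}
Let $0<\delta\le1$, $0<A\le\delta^{-3}$ and $p_1,\dots,p_P\in X$. There is a continuous function $u\le0$ on $\mathbb T$ such that $\Hs u\ge-AI$, $u\le-1/\delta$ on each $B(p_i,2\delta)$, and
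\[
|\{u<0\}|\lesssim PA^{-n}.
\]
\end{lem}

\begin{proof}
Let $\Gamma=\{p_1,\dots,p_P\}+\Z^{3n}$ and
\[
\psi(q)=\min\{0,\ \delta^{-3}\operatorname{dist}(q,\Gamma)^2-5/\delta\}.
\]
Then $\psi\le-1/\delta$ on the given balls, $|\{\psi<0\}|\lesssim P\delta^{3n}$, and $\psi-\delta^{-3}|q|^2$ is concave. Let $\mathcal F$ consist of the continuous periodic functions $f\le\psi$ with $\Hs f\ge-AI$. It contains the constant $-5/\delta$ and is closed under maxima. Put $u=\sup\mathcal F$.

If $f\in\mathcal F$ and $h\in X$, then $\frac12(f(\cdot+h)+f(\cdot-h))-\delta^{-3}|h|^2$ is also in $\mathcal F$. Hence
\[
\tfrac12\big(u(q+h)+u(q-h)\big)\le u(q)+\delta^{-3}|h|^2 .
\]
Since $u$ is bounded, $u-\delta^{-3}|q|^2$ is concave, and so $u$ is continuous. By compactness $u$ is a uniform limit of members of $\mathcal F$, so $u\in\mathcal F$. Its Hessian is bounded above and its Laplacian is bounded below. Thus $u\in C^{1,1}$, and almost everywhere
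\begin{equation}\label{eq:hess}
0\le AI+\Hs u\le7\delta^{-3}I .
\end{equation}

We claim that $\det(AI+\Hs u)=0$ almost everywhere on $\{u<\psi\}$. Otherwise there is a point $q_0$ of this set where $u$ has a second-order Taylor polynomial $p$ with $AI+\Hs p>0$. Choose $\eps>0$ small, then $r>0$ small, and put
\[
\tilde p=p-\eps|q-q_0|^2+\eps r^2/2 .
\]
Then $\Hs\tilde p\ge-AI$, $\tilde p<\psi$ on $B(q_0,r)$, and $\tilde p<u$ near $\partial B(q_0,r)$. Replace $u$ by $\max\{u,\tilde p\}$ on this ball in $\mathbb T$. The result lies in $\mathcal F$ and exceeds $u$ at $q_0$, a contradiction.

Almost everywhere on $\{u=0\}$ we have $D^2u=0$. The remaining set $\{u=\psi<0\}$ has measure $O(P\delta^{3n})$. Lemma \ref{lem:mass} and \eqref{eq:hess} now give
\[
A^n\le A^n|\{u=0\}|+O(P).\qedhere
\]
\end{proof}

\section{Extension of thin sets}

\subsection{The covering bound}

We first use translates of the configuration to make the extension dense. We then dig wells on the translates of $E$, and show that the potential is very negative along the extended lines. This forces it to be negative on a set of fixed measure, which is possible only if there are many wells.

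\begin{proof}[Proof of Theorem \ref{thm:ext}]
Put $F=B(0,1)\cap\bigcup\cL$, $M=N_{1/Q}(F)$ and $P=N_\delta(E)$. We may assume that $\cL\neq\varnothing$. Since $M\lesssim Q^n$ and $P\ge1$, we may also assume $Q\ge100$. Note that $Q\le3/\delta$.

\smallskip\noindent\textbf{Choosing the potential.}
The $1/Q$-neighbourhood of $F$ projects to a set of measure $\gtrsim MQ^{-n}$ in $\R^n/\Z^n$. This torus has a $1/Q$-net with $O(Q^n)$ points. By a union bound, some
\[
K\lesssim Q^nM^{-1}\log Q
\]
random translates of the neighbourhood cover the net. So there are $z_1,\dots,z_K$ such that every point of $\R^n$ is within $2/Q$ of
\[
F^*=\bigcup_k(F+z_k)+\Z^n .
\]

Cover $\bigcup_k(E+z_k)$ by $KP$ balls of radius $\delta$. Apply Lemma \ref{lem:wells} to their centres, with
\[
A=c_0Q/(\log Q)^2,
\]
where $c_0>0$ is a small constant. Let $u$ be the resulting function, and put $\phi=u+\frac A4|Y|^2$. Then $\Hs\phi\ge0$ and $u\le\phi\le\frac A4|Y|^2$, and $\phi$ is periodic in $y$.

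\smallskip\noindent\textbf{Propagation along a line.}
We show that
\begin{equation}\label{eq:line}
\phi\le-c_1Q/\log Q+31A\qquad\text{on }B(z,3/Q),\text{ for every }z\in F^*,
\end{equation}
where $c_1>0$ is independent of $c_0$.

The point $z$ lies on a translate of a line of $\cL$. After a real translation and a real rotation, neither of which changes $|Y|$, we may assume that $z=0$ and that this line is the first axis. Write $q=(\tau,\eta)$ with $\tau\in\R^3$ and $\eta\in\R^{3d}$. The $Q$ given points are $(t_k,0)$, where the $t_k\in\R e_1$ are $\delta$-separated and $|t_k|\le2$. Let $W_k$ be the closed ball of radius $\delta/2$ about $(t_k,0)$. On $W_k$ we have $u\le-1/\delta$. Define
\[
\Omega=\{|\tau|<10,\ |\eta|<1\}\setminus\bigcup_kW_k,\qquad
G=\frac Q8-\sum_{k=1}^Q\frac1{|\tau-t_k|},\qquad g=1-\frac1{|\eta|},
\]
and, for a small constant $c>0$,
\[
\Psi=\frac{c}{\log Q}\,\chi(G,g)+31A .
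\]
On $\overline\Omega$, we have $\chi(G,g)=G$ near $\{\eta=0\}$ and $\chi(G,g)=g$ near each set $\{\tau=t_k\}$. So $\Psi$ is smooth there.

Off its poles $G$ is harmonic in $\tau$ and independent of $\eta$, so $\Hs G=0$. By \eqref{eq:fund}, $\Hs g$ annihilates the columns $w=(w_1,\eta^*\lambda)$ with $w_1,\lambda\in\mathbb H$. These form a two-dimensional right $\mathbb H$-subspace, so a nonzero one also satisfies $\nabla(G-g)\,w=0$. By \eqref{eq:max}, $\Hs\Psi$ has a nonzero null vector at every point of $\Omega$.

Next we compare boundary values. We have $\phi\le31A$ on $\overline\Omega$. If $|\tau|=10$ then $G\ge0$, and if $|\eta|=1$ then $g=0$. In both cases $\phi\le\Psi$.

On $\partial W_k$, either $|\eta|\ge\delta/4$, in which case $g\ge-4/\delta$, or else $\delta/4\le|\tau-t_k|\le\delta/2$. In the second case the separation of the $t_j$ gives
\[
G\ge-\frac4\delta-2\sum_{i=1}^Q\frac{2}{i\delta}\ge-\frac{C\log Q}{\delta}.
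\]
For $c$ small it follows that $\Psi\ge-1/\delta+31A\ge\phi$ on $\partial W_k$. Lemma \ref{lem:comp} now gives $\phi\le\Psi$ on $\Omega$.

If $|q|\le3/Q$, then $G\le Q/8-Q/3$ and $g\le1-Q/3$, so $\chi(G,g)\le-Q/6$. This proves \eqref{eq:line} at points of $\Omega$. On the balls $W_k$ it follows from $u\le-1/\delta\le-Q/3$.

\smallskip\noindent\textbf{Propagation off the real space.}
Take $c_0$ small and put $h=c_1Q/(2\log Q)$. Every point with $|Y|\le1/Q$ is within $3/Q$ of $F^*$. Hence \eqref{eq:line} gives $\phi\le-h$ on $\{|Y|\le1/Q\}$. Also $\phi\le A/4$ on $\{|Y|=1\}$. By \eqref{eq:fund} and Lemma \ref{lem:comp},
\[
\phi\le\frac A4+\Big(h+\frac A4\Big)\frac{\log|Y|}{\log Q}\qquad\text{for }1/Q\le|Y|\le1 .
\]
For $|Y|\le1/4$ the right side is at most $A/4-2h/\log Q$, which is negative if $c_0$ is small.

Thus $u<0$ on $\{|Y|\le1/4\}$, a set of measure $\gtrsim1$ in $\mathbb T$. Lemma \ref{lem:wells} gives $KP\gtrsim A^n$, that is,
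\[
Q^nM^{-1}(\log Q)\,P\gtrsim Q^n(\log Q)^{-2n}.\qedhere
\]
\end{proof}

Because the bound is uniform in $\delta$, we may shrink $E$ at no cost. This gives a version for directions.

\begin{cor}\label{cor:dir}
Let $E\subseteq B(0,R)$ with $R\ge1$, and let $0<\delta\le1$ and $Q\ge1$. Let $D$ be the set of directions of a family of lines, each containing $Q$ points of $E$ that are $\delta$-separated. Then
\[
Q\,N_{1/Q}(D)\lesssim(\log2Q)^{2n+1}N_\delta(E).
\]
\end{cor}

\begin{proof}
The case $Q=1$ is trivial. For $Q\ge2$, apply Theorem \ref{thm:ext} to $E/(RQ)$ at scale $\delta/(RQ)$. The rescaled lines pass within $1/Q$ of the origin. So the cone $\{\rho\omega:\omega\in D,\ 0\le\rho\le\frac12\}$ lies within $1/Q$ of the part of their union in $B(0,1)$. This cone has covering number $\gtrsim QN_{1/Q}(D)$ at scale $1/Q$.
\end{proof}

\subsection{Hausdorff and packing dimension}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
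Fix $0<\sigma<s$. By countable stability and scaling, it suffices to take $E\subseteq B=B(0,1)$, to consider the lines whose section has dimension greater than $\sigma$, and to estimate their union inside $B$. For $G\subseteq B$, let $F_m(G)$ be the part in $B$ of the union of the lines containing $\lceil2^{\sigma m}\rceil$ points of $G$ that are $2^{-m}$-separated. Theorem \ref{thm:ext} gives
\begin{equation}\label{eq:Fm}
N_{2^{-\sigma m}}(F_m(G))\lesssim m^{2n+1}N_{2^{-m}}(G).
\end{equation}

Let $a>\hdim E$. There are sets $G_m\subseteq B$ with $N_{2^{-m}}(G_m)\le2^{am}$ such that each point of $E$ lies in infinitely many of them. If $\hdim(E\cap\ell)>\sigma$, then $\ell\cap B\subseteq F_m(G_m)$ for infinitely many $m$. Indeed, otherwise the sets $\ell\cap G_m$ would provide covers showing that $\hdim(E\cap\ell)\le\sigma$. By \eqref{eq:Fm}, the set $\limsup_mF_m(G_m)$ has Hausdorff dimension at most $a/\sigma$.

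Now let $a>\pdim E$, and write $E=\bigcup_jE_j$ with $N_{2^{-m}}(E_j)\lesssim_j2^{am}$. If $\hdim(E\cap\ell)>\sigma$, then some $E_j\cap\ell$ has lower box dimension greater than $\sigma$. So $\ell\cap B$ lies in one of the countably many sets $\bigcap_{m\ge m_0}F_m(E_j)$. Each of these has upper box dimension at most $a/\sigma$.

If instead $\pdim(E\cap\ell)>\sigma$, then some $E_j\cap\ell$ has upper box dimension greater than $\sigma$. So $\ell\cap B\subseteq\limsup_mF_m(E_j)$, a set of Hausdorff dimension at most $a/\sigma$.

In each case let $\sigma$ increase to $s$ and let $a$ decrease to the relevant dimension.
\end{proof}

\section{Incidence bounds for tubes}\label{s:inc}

\subsection{Separated directions}

Put $\Lambda=\log(2/\delta)$. By an incidence we mean a line together with one of its marked points.

\begin{lem}\label{lem:mult}
Let $\delta\le r\le1$, $\theta>0$ and $Q\ge1$. Let $\cL$ be $(Q,r)$-marked with $\theta$-separated slopes. At least three quarters of the incidences lie in grid $r$-cubes that contain at most
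\[
M=C\Lambda^{2n+1}\max\{1,(\theta Q)^{-d}\}
\]
incidences.
\end{lem}

\begin{proof}
Call the other cubes heavy. There are at most $Q|\cL|/M$ of them. If they contain more than a quarter of the incidences, then at least $|\cL|/8$ lines have at least $Q/8$ marked points in heavy cubes. The directions of these lines have covering number $\gtrsim|\cL|\min\{1,(\theta Q)^d\}$ at scale $1/\lceil Q/8\rceil$. By Corollary \ref{cor:dir}, the number of heavy cubes is
\[
\gtrsim\Lambda^{-2n-1}Q|\cL|\min\{1,(\theta Q)^d\}.
\]
This is a contradiction if $C$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:st}]
Call a pair of consecutive marked points on a line an edge. Its length is the difference of the $t$-coordinates. By pigeonholing, there are $r=2^i\Delta$ with $i\ge0$, an integer $Q'\gtrsim Q/\Lambda$, and a subfamily $\cL'$ with $|\cL'|\gtrsim|\cL|/\Lambda$, such that each line of $\cL'$ has $Q'$ edges of length in $[r,2r)$. Keep only these edges. Their left endpoints make $\cL'$ a $(Q',r)$-marked family. We apply Lemma \ref{lem:mult} to it twice.

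First, for three quarters of the edges, the grid $r$-cube containing the left endpoint contains at most
\[
M_1=C\Lambda^{2n+1}\max\{1,(\theta Q')^{-d}\}
\]
left endpoints, counted with multiplicity.

Second, split $\cL'$ into clusters, according to the grid cube of side $\kappa=\delta/r$ that contains the parameter $(x,v)$. If this cube has corner $(x_0,v_0)$, apply to the cluster the map
\[
(t,y)\mapsto\big(t,(y-x_0-tv_0)/\kappa\big).
\]
The image is a $(Q',r)$-marked family with $\theta/\kappa$-separated slopes. Since $\kappa\le\delta/\Delta$, Lemma \ref{lem:mult} applies to it with
\[
M_2=C\Lambda^{2n+1}\max\Big\{1,\Big(\frac{\delta}{\Delta\theta Q'}\Big)^d\Big\}
\]
in place of $M$. Call an edge good if it satisfies both conclusions. At least half of the edges are good.

Fix an ordered pair of grid $\delta$-cubes, and consider the good edges whose endpoints lie in them. Any two of the lines involved are $O(\delta)$-close at two times at least $r$ apart. So their parameters are $O(\kappa)$-close, and they belong to $O(1)$ clusters. The map above sends a $\delta$-cube to a set of diameter $O(r)$. Hence there are $O(M_2)$ such edges.

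For a grid $r$-cube $B$, let $I_B$ be the number of good edges starting in $B$. Let $P_B$ be the number of grid $\delta$-cubes meeting $E$ in a fixed large dilate of $B$. We have shown that $I_B\le M_1$ and $I_B\lesssim M_2P_B^2$. Therefore $P_B\gtrsim I_B(M_1M_2)^{-1/2}$, and
\[
N_\delta(E)\gtrsim\sum_BP_B\gtrsim Q'|\cL'|\,(M_1M_2)^{-1/2}.
\]
Since $\delta\le\Delta$, this is the stated bound.
\end{proof}

\subsection{Well-spaced lines}

The proof above used two points of a line at a single scale. We now use two points at each scale where the marked set branches. Each step either coarsens the position or refines our knowledge of the line, and the two outcomes have equal weight. The result is a random walk on scales. Below, $H$ and $I$ denote Shannon entropy and mutual information, and $a_+=\max\{a,0\}$.

\begin{proof}[Proof of Theorem \ref{thm:ws}]
\textbf{Reductions.}
Fix a large integer $k=k(\eps)$ and let $K=k^3$. At the cost of constants depending on $K$, we may assume that $\delta=2^{-m}$ with $m=Kh$ and $h$ large. Put $a=\log W$.

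Pigeonhole from fine scales to coarse ones, and then among the lines. This reduces $Q$ and $|\cL|$ by factors $m^{O_K(1)}$ and gives the following uniformity. For each $j\in\{0,h,\dots,m-h\}$ there is $N_j$ such that, on every line, each dyadic interval of length $2^{-j}$ containing marked times has exactly $N_j$ subintervals of length $2^{-j-h}$ containing marked times. Then $Q=\prod N_j$. Call $j$ branching if $N_j\ge K$.

Choose $\ell\in\cL$ uniformly, and then a marked time $t$ on $\ell$ uniformly. Write $[\,\cdot\,]_j$ for the dyadic cube of side $2^{-j}$ containing a point, identify $\ell$ with its parameter, and let $t_j$ be the left endpoint of $[t]_j$. For $i+j\le m$ define
\[
Z_{i,j}=\big([\ell]_i,\ [t]_j,\ [\ell(t_j)]_{i+j}\big),\qquad R(i,j)=H(\ell\mid Z_{i,j}).
\]
Since $\log N_\delta(E)+O(1)\ge H(Z_{0,m})=\log(Q|\cL|)-R(0,m)$, it suffices to prove
\begin{equation}\label{eq:goal}
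R(0,m)\le d\max\{0,\ a-\tfrac12\log Q,\ 2a-m\}+O(m/k)+O_K(1).
\end{equation}

The map $(x,v)\mapsto(\ell(t_j),v)$ is uniformly bi-Lipschitz. So the separation of the lines gives
\begin{equation}\label{eq:base}
R(i,j)\le d(a-i)_++d(a-i-j)_++O(1).
\end{equation}

\smallskip\noindent\textbf{One step of the walk.}
Suppose that $j$ is branching, $j'\ge j+h$ and $i+j'\le m$. We claim that
\begin{equation}\label{eq:step}
R(i,j')\le\tfrac12R(i,j)+\tfrac12R(i+j'-j,j)+O(h).
\end{equation}
Let $t'$ be a conditionally independent copy of $t$ given $(\ell,[t]_j)$. Write $Z_0=Z_{i,j}$ and $Z=Z_{i,j'}$, and let $Z'$ be the copy of $Z$ formed with $t'$. Given $(\ell,Z_0)$, the variables $Z$ and $Z'$ are independent. Hence $I(\ell;Z,Z'\mid Z_0)\le2I(\ell;Z\mid Z_0)$, which rearranges to
\[
2H(\ell\mid Z,Z_0)\le H(\ell\mid Z_0)+H(\ell\mid Z,Z',Z_0).
\]
The variable $Z$ determines $Z_0$ up to $O(1)$ choices, so the left side is $2R(i,j')+O(1)$.

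With probability at least $1-3/K$ we have $|t_{j'}-t'_{j'}|\ge2^{-j-h}$. In that event $(Z,Z')$ determines $\ell$ to within $O(2^{-(i+j'-j-h)})$, and $\ell(t_j)$ to within $O(2^{-(i+j'-h)})$. So it determines $Z_{i+j'-j,j}$ up to $2^{O(h)}$ choices. In the other event there are at most $2^{O(m)}$ choices. Thus
\[
H(Z_{i+j'-j,j}\mid Z,Z')=O(h+m/K)=O(h),
\]
and $H(\ell\mid Z,Z',Z_0)\le R(i+j'-j,j)+O(h)$. This proves \eqref{eq:step}.

\smallskip\noindent\textbf{Running the walk.}
Let $j_1$ be the first branching scale, and let $j_{p+1}$ be the first branching scale that is at least $j_p+kh$. This stops at some $j_b$ with $b\le k^2$, where $b=0$ if no scale branches. Put $j_0=0$, $j_{b+1}=m$ and $\eta_p=j_{p+1}-j_p$. Let $\epsilon_0,\dots,\epsilon_b$ be independent and uniform on $\{0,1\}$. Apply \eqref{eq:step} at $j_b,\dots,j_1$ in turn, and then apply \eqref{eq:base} with $j=j_1$. We obtain
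\[
R(0,m)\le2d\,\mathbb E(a-\Sigma)_++O(m/k),\qquad\Sigma=\sum_{p=0}^b\epsilon_p\eta_p .
\]

Put $\eta_0'=0$ and $\eta_p'=\min\{kh,\eta_p\}$ for $p\ge1$, and let $f=\sum\eta_p'\le m$. Each branching block $[j,j+h)$ lies in some $[j_p,j_p+\eta_p')$. Hence $f\ge\log Q-K\log K$.

Write $\Sigma=\Sigma'+\Sigma''$ with $\Sigma'=\sum\epsilon_p\eta_p'$. The variance of $\Sigma'$ is at most $khm=(m/k)^2$, so $\mathbb E|\Sigma'-f/2|\le m/k$. The variable $\Sigma''$ takes values in $[0,m-f]$ and has mean $(m-f)/2$. By convexity,
\begin{align*}
2\,\mathbb E(a-\Sigma)_+&\le(a-f/2)_++(a-m+f/2)_++2m/k\\
&\le\max\{0,\ a-f/2,\ 2a-m\}+2m/k .
\end{align*}
This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gsw}]
We may assume that $\delta$ is small in terms of $\eps$. By pigeonholing there are $Q$ and $\cL'\subseteq\cL$ such that each line of $\cL'$ has $Q$ points in the rich cubes with $\delta$-separated $t$-coordinates, and
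\[
Q|\cL'|\gtrsim rP_r/\Lambda .
\]
Theorem \ref{thm:ws} with $\eps/8$ in place of $\eps$ gives
\[
r\lesssim_\eps\delta^{-\eps/4}\max\{1,\ \delta^dW^{2d},\ (W^2/Q)^{d/2}\}.
\]
By the hypothesis on $r$, the maximum is attained by the last term. So $Q\lesssim_\eps\delta^{-\eps/2}W^2r^{-2/d}$. Finally, $P_r\lesssim\Lambda QW^{2d}/r$.
\end{proof}

\subsection{Sharpness}

\begin{eg}[Sharpness of Theorems \ref{thm:st} and \ref{thm:ws}]\label{eg}
We adapt the usual lattice construction \cite{Wol}, ignoring constant factors and bounded affine changes of coordinates. The first term in each minimum is the trivial upper bound $Q|\cL|$.

Let $Q\le W^2$, with $W$ an integer. Take all $W^{2d}$ lines with $x,v\in W^{-1}\Z^d\cap[0,1)^d$. On each, mark the same $Q$ rational times, with denominators $O(\sqrt Q)$. These times are $\gtrsim1/Q$ apart. At a time with denominator $q$ the marked points lie in $(qW)^{-1}\Z^d$. So
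\[
|E|\lesssim Q(W\sqrt Q)^d=Q|\cL|\,(Q/W^2)^{d/2}.
\]
This attains the second term of Theorem \ref{thm:ws}. Marking common times also gives $N_\delta(E)\lesssim Q\delta^{-d}$, which attains the third.

Now apply the projective map $(t,y)\mapsto(1,y)/(t+\sqrt2)$. The new slopes are $x-\sqrt2\,v$. They are $\gtrsim W^{-2}$ apart, because $\sqrt2$ is badly approximable. With $\theta=W^{-2}$ this attains the second term of Theorem \ref{thm:st}, for every $\delta$ and every $\Delta\le1/Q$.

The third term of Theorem \ref{thm:st} is the smallest when $\theta\le\theta':=\delta/(\Delta Q)$. Take the last example with $\theta'$ in place of $\theta$, and shrink it by the factor $\Delta Q$. Replace each line by $(\theta'/\theta)^d$ lines with the same intercept and with $\theta$-separated slopes within $\theta'$ of the original. Over the marked times these lines stay within $\theta'\Delta Q=\delta$ of the original line. The new family has $\theta^{-d}$ lines, and
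\[
N_\delta(E)\lesssim Q(Q/\theta')^{d/2}=Q|\cL|\,(\theta Q)^d(\Delta/\delta)^{d/2}.
\]
\end{eg}

Conjecture \ref{conj} remains out of reach of these arguments. Its sections may branch at every scale while its lines are far from well spaced, and in that case Theorem \ref{thm:st} gives only the exponent $sn$.

\begin{thebibliography}{99}

\bibitem{Ale} S.~Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. \textbf{127} (2003).

\bibitem{Ars} B.~Arsovski, \emph{The $p$-adic Kakeya conjecture}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem{BT} E.~Bedford and B.~A.~Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. \textbf{37} (1976).

\bibitem{Bou} J.~Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. \textbf{1} (1991).

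\bibitem{BF} R.~E.~G.~Bushling and J.~B.~Fiedler, \emph{Bounds on the dimension of lineal extensions}, arXiv:2404.16315.

\bibitem{CSWZ} A.~Cohen, P.~Shmerkin, H.~Wang and D.~Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem{Dem} J.-P.~Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. \textbf{37} (1993).

\bibitem{Dvi} Z.~Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. \textbf{42} (2013).

\bibitem{F1} J.~B.~Fiedler, \emph{On the packing dimension of unions and extensions of $k$-planes}, arXiv:2508.18257.

\bibitem{F2} J.~B.~Fiedler, \emph{The information content of points on lines and $k$-plane extensions}, arXiv:2510.11645.

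\bibitem{GSW} L.~Guth, N.~Solomon and H.~Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019).

\bibitem{Kel} T.~Keleti, \emph{Are lines much bigger than line segments?}, Proc. Amer. Math. Soc. \textbf{144} (2016).

\bibitem{KM} T.~Keleti and A.~M\'ath\'e, \emph{Equivalences between different forms of the Kakeya conjecture and duality of Hausdorff and packing dimensions for additive complements}, arXiv:2203.15731.

\bibitem{Kul} N.~Kulkarni, \emph{A Kakeya estimate for sticky sets using a planebrush}, arXiv:2611.41538.

\bibitem{OA} OpenAI, \emph{The Kakeya maximal conjecture in three dimensions} and \emph{Every four-dimensional Kakeya set has full Hausdorff dimension}, preprints (2026), github.com/openai/math.

\bibitem{OS} T.~Orponen and P.~Shmerkin, \emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677.

\bibitem{RW} K.~Ren and H.~Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

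\bibitem{Sze} L.~A.~Sz\'ekely, \emph{Crossing numbers and hard Erd\H{o}s problems in discrete geometry}, Combin. Probab. Comput. \textbf{6} (1997).

\bibitem{WZ} H.~Wang and J.~Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem{Wol} T.~Wolff, \emph{Recent work connected with the Kakeya problem}, in Prospects in Mathematics, Amer. Math. Soc. (1999).

\bibitem{Zha} R.~Zhang, \emph{Polynomials with dense zero sets and discrete models of the Kakeya conjecture and the Furstenberg set problem}, Selecta Math. \textbf{23} (2017).

\end{thebibliography}

\end{document}
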